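\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Coh}{\mathrm{H}^{\bullet}}
\newcommand{\Qb}{\bar{Q}}

\begin{document}

\title{On the BV operator on loop spaces and the chiral de Rham complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
Semidensities on an odd symplectic supermanifold carry a canonical Batalin--Vilkovisky operator. This was found by H.~Khudaverdian \cite{kh}, and P.~\v Severa \cite{se} explained it by the spectral sequence of a bicomplex. On $\Pi T^{*}V$ the semidensities are the differential forms on $V$, and the operator is $d$. Field theory asks for
\[
\Delta=e^{-S}\,d\,e^{S}
\]
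with $S$ a non-quadratic local functional on an infinite-dimensional $V$, and there even the existence of $\Delta$ is a problem. We construct it, with no perturbative expansion, when $V$ is the loop space of $\C^{n}$ and $S$ is Floer's action for the real part of an arbitrary polynomial $W$. It is the total differential of a bicomplex, whose spectral sequence we compute for a class of $W$ containing all quasihomogeneous isolated singularities. In physical terms, we prove that the BPS states of the interacting $N=(2,2)$ Landau--Ginzburg model on a circle are given exactly, at every momentum and every coupling, by the free-field complex going back to E.~Witten \cite{wi}.

\subsection*{Two differentials on the loop space}

We write loops in $\C^{n}$ as $\phi(s)=\sum_{k\in\mathbb{Z}}\phi_{k}e^{iks}$, and $\int$ is the mean over the circle. The index $a$ of the components $\phi_{k}^{a}$ is usually suppressed and summed over. A \emph{cutoff} is a finitely supported sequence $T$ with $0\le T_{k}\le1$ and $T_{0}=1$; it acts on loops by $\phi_{k}\mapsto T_{k}\phi_{k}$. For a holomorphic polynomial $W$ on $\C^{n}$ put
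\[
\mu=\sum_{k}k|\phi_{k}|^{2},\qquad w=\int W(T\phi),\qquad S=\mu+w+\bar{w}.
\]
Let $V_{K}$ be the space of loops with modes $|k|\le K$. If $T$ is supported in this range, then on $\Omega(V_{K})$ we have $\Delta=Q+\Qb$, where
\[
Q=e^{-\mu}\bar{\partial}e^{\mu}+\partial w\wedge,\qquad\Qb=e^{-\mu}\partial e^{\mu}+\bar{\partial}\bar{w}\wedge.
\]

Let $\cH_{K}$ be the space of $L^{2}$ forms on $V_{K}$, with $d\phi_{k}^{a},d\bar{\phi}_{k}^{a}$ orthonormal, and let $\cS_{K}\subset\cH_{K}$ be the Schwartz forms. For $k\ne0$ let $\Omega_{k}$ be the positive multiple of norm one of
\[
e^{-|k||\phi_{k}|^{2}}\quad(k>0),\qquad e^{-|k||\phi_{k}|^{2}}\prod_{a}d\phi_{k}^{a}\wedge d\bar{\phi}_{k}^{a}\quad(k<0).
\]
We embed $\cH_{K-1}$ in $\cH_{K}$ by multiplication with $\Omega_{K}\Omega_{-K}$. Our space of semidensities is the completion $\cH$ of $\cS=\bigcup\cS_{K}$, i.e.~the Fock space of semi-infinite forms. It has a \emph{degree}, equal on $\cH_{K}$ to the degree of forms minus $2nK$. It also has a \emph{momentum} $P$, the generator of rotations of loops, for which $\phi_{k},d\phi_{k}$ have weight $k$ and their conjugates have weight $-k$. A subscript $\ell$ will denote the part where $P=\ell$.

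We shall check below that $Q$, $\Qb$ and their adjoints act on $\cS$, commute with $P$, and satisfy
\begin{equation}
Q^{2}=\Qb^{2}=\{Q,\Qb\}=\{Q,\Qb^{*}\}=0,\qquad\{Q,Q^{*}\}=H-P,\qquad\{\Qb,\Qb^{*}\}=H+P.\label{eq:susy}
\end{equation}
The operator $H$ so defined is the Hamiltonian of the Landau--Ginzburg (or Wess--Zumino) model with superpotential $W$ and cutoff $T$. We write $Q_{T}$, $H_{T}$ when the cutoff has to be shown.

The answer will be given in terms of the chiral de Rham complex $\cC$ of $\C^{n}$ \cite{msv}. Take even generators $x_{k}^{a},y_{k}^{a}$ and odd generators $\theta_{k}^{a},\iota_{k}^{a}$ ($k\in\mathbb{Z}$), whose only non-zero supercommutators are $[y_{k}^{a},x_{k}^{a}]=\{\iota_{k}^{a},\theta_{k}^{a}\}=1$. Then $\cC$ is the module induced from a vector killed by $y_{k},\iota_{k}$ for $k\ge0$ and by $x_{k},\theta_{k}$ for $k<0$. The degrees of $x,y,\theta,\iota$ are $0,0,1,-1$. The weight of $x_{k},\theta_{k}$ is $k$, and that of $y_{k},\iota_{k}$ is $-k$. The part $\cC_{\ell}$ of weight $\ell$ is a free $\C[x_{0}]$-module of finite rank, and is zero for $\ell<0$. There are two differentials on it (see \cite{bo}),
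\[
\delta=\sum_{k}\theta_{k}^{a}\,(\partial_{a}W)_{-k},\qquad d^{\mathrm{ch}}=\sum_{k}\theta_{k}y_{k},
\]
where $(F)_{k}$ is the coefficient of $e^{iks}$ in $F(\sum x_{j}e^{ijs})$. The $x$'s and $\theta$'s supercommute, so we may let those of negative weight act first. Hence only the modes $|k|\le\ell$ contribute to $\delta$ on $\cC_{\ell}$.

Call $W$ \emph{confining} if there are smooth functions $v^{1},\dots,v^{n}$ on $\C^{n}$ and $0<\epsilon\le1$ such that
\begin{equation}
v^{a},\quad\bar{\partial}v^{a},\quad\sum_{a}v^{a}\partial_{a}W-1,\quad\sum_{a}v^{a}\partial_{a}\partial^{\alpha}W\ \ (\alpha\neq0)\qquad\text{are }O(|x|^{-\epsilon})\text{ at infinity.}\label{eq:conf}
\end{equation}
Then $|dW|\to\infty$, so $W$ has finitely many critical points. Suppose that $W_{0}$ has an isolated critical point and is quasihomogeneous of weight $1$, for weights $0<q_{a}<1$ of the variables. Then $W_{0}$ plus any terms of lower weight is confining. Indeed, put $v^{a}=\overline{\partial_{a}W_{0}}/|dW_{0}|^{2}$ on the unit sphere, extend it with weight $q_{a}-1$, and cut it off near $0$; at infinity all the expressions in (\ref{eq:conf}) are sums of terms of negative weight. In particular every polynomial of degree at least $2$ in one variable is confining.

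\begin{thm*}
Let $W$ be any polynomial on $\C^{n}$.
\begin{enumerate}
\item As $T\to1$ pointwise, $H_{T}$ converges in the strong resolvent sense to a self-adjoint operator $H\ge|P|$ on $\cH$. The operators $Q_{T}(1+H_{T})^{-1/2}$, $\Qb_{T}(1+H_{T})^{-1/2}$ and their adjoints converge strongly. The limits do not depend on the sequence of cutoffs, and define operators $Q,\Qb,Q^{*},\Qb^{*}$ on $\cH^{\infty}=\bigcap_{j}\operatorname{Dom}H^{j}$ which satisfy (\ref{eq:susy}).
\end{enumerate}
If $W$ is confining, then moreover:
\begin{enumerate}
\setcounter{enumi}{1}
\item $H$ has compact resolvent.
\item For every $\ell$, the cohomology of $(\cH_{\ell}^{\infty},Q)$, which is the space of BPS states $H=P=\ell$, is naturally isomorphic as a graded vector space to $\Coh(\cC_{\ell},\delta)$.
\item The next differential $\Qb$ becomes $d^{\mathrm{ch}}$. It is acyclic for $\ell\ne0$ and vanishes for $\ell=0$, and the cohomology of $\Delta=Q+\Qb$ on $\cH^{\infty}$ is $\C[x]/(\partial_{1}W,\dots,\partial_{n}W)$, placed in degree $n$.
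\end{enumerate}
\end{thm*}
The main statements are (1) and (3). For $n=1$ the model was constructed by Jaffe, Lesniewski and Weitsman \cite{jlw1,jlw2,jl}, who used functional integrals and computed its index. Jaffe \cite{ja} computed the elliptic genus of a version with twisted boundary conditions, under elliptic bounds on $W$. These are Euler characteristics. The cohomology itself was computed by Klimek and Lesniewski for constant loops \cite{kl1} and, with smooth coefficients, for a fixed cutoff \cite{kl2}. Without a cutoff, the case $\ell=0$ was known for $n=1$ and weakly coupled massive $W$, by cluster expansions (\cite{jw}; see also \cite[\S4.2]{ri}).

The difficulty in (3) is that small eigenvalues of $H_{T}-P$ might tend to zero as the cutoff is removed, which no index would notice. We exclude this by making two formal arguments of physics quantitative: the conjugation of supercharges \cite{wi82}, and the independence of their cohomology of the K\"ahler potential \cite{cv}. Momentum cutoffs keeping all four supercharges are also known in physics \cite{ks}.

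\subsection*{Operators with a cutoff}

On forms, let $\theta_{k}=d\phi_{k}\wedge$ and $\bar{\theta}_{k}=d\bar{\phi}_{k}\wedge$, with adjoints $\iota_{k}$ and $\bar{\iota}_{k}$. Let $w_{k}$, $w_{jk}$ be the derivatives of $w$, and
\[
A_{k}=\frac{\partial}{\partial\bar{\phi}_{k}}+k\phi_{k},\qquad B_{k}=\frac{\partial}{\partial\phi_{k}}+k\bar{\phi}_{k}.
\]
The only non-zero commutators among $A,B,A^{*},B^{*}$ are $[A_{k},A_{k}^{*}]=[B_{k},B_{k}^{*}]=2k$ (in each component), and $A_{k},B_{k}^{*}$ commute with holomorphic functions. We have
\begin{equation}
Q=\sum_{k}(\bar{\theta}_{k}A_{k}+\theta_{k}w_{k}),\qquad\Qb=\sum_{k}(\theta_{k}B_{k}+\bar{\theta}_{k}\bar{w}_{k}),\qquad A_{k}+B_{k}^{*}=2k\phi_{k}.\label{eq:Q}
\end{equation}
The first three relations in (\ref{eq:susy}) are immediate. Next, $\{Q,\Qb^{*}\}=2\sum k\phi_{k}w_{k}$ vanishes because $w$ is invariant under rotations. Finally
\[
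\{Q,Q^{*}\}=\sum_{k}\left(A_{k}^{*}A_{k}+2k\bar{\theta}_{k}\bar{\iota}_{k}+|w_{k}|^{2}\right)+\sum_{j,k}\left(w_{jk}\theta_{j}\bar{\iota}_{k}+\bar{w}_{jk}\bar{\theta}_{j}\iota_{k}\right),
\]
and subtracting this from its complex conjugate $\{\Qb,\Qb^{*}\}$ leaves $2P$.

Up to a factor, $\Omega_{k}$ is the only form in $\phi_{k}$ killed by $A_{k},B_{k},\iota_{k},\bar{\iota}_{k}$ if $k>0$, or by their adjoints if $k<0$. So our operators are compatible with the embeddings. A mode with $T_{k}=0$ contributes to $H$ just $|k|$ times its number operator, whose kernel is spanned by $\Omega_{k}$.

For either choice of sign put
\[
d_{\pm}=Q\pm\Qb,\qquad D=d_{\pm}+d_{\pm}^{*},\qquad D'=d_{\pm}-d_{\pm}^{*}.
\]
Then $D^{2}=-D'^{2}=2H$ and $\{D,D'\}=0$. Each of the four supercharges $Q,\Qb,Q^{*},\Qb^{*}$ commutes with $H$ and sends $\Psi\in\cS$ to a vector of norm at most $\|D\Psi\|$.

On $V_{K}$, $D$ is a first order elliptic operator with constant coefficients plus a Hermitian polynomial matrix. Its commutator with a function $f$ is bounded pointwise by an absolute constant times $|df|$, and the same holds for the supercharges. Cutting off at infinity therefore shows that $D$ is essentially self-adjoint on $\cS_{K}$. If $(D-i\lambda)\Psi=u\in\cS_{K}$ with $\lambda\neq0$ real, then
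\begin{equation}
|\lambda|\,\|f\Psi\|\le\|fu\|+\mathrm{const}\,\bigl\||df|\Psi\bigr\|\label{eq:weight}
\end{equation}
for bounded $f$ with bounded $df$. Using bounded approximations of powers of $(1+\sum|\phi_{k}|^{2})^{1/2}$, we see by induction that $\Psi$ times any polynomial is in $L^{2}$. The equation then gives the same for all derivatives of $\Psi$. Thus $D-i\lambda$ is a bijection of $\cS_{K}$, and of $\cS$. In particular $\cS$ is a core for all powers of $D$.

\subsection*{Moments}

From now on $m\ge2$ is a bound for the degree of $W$, $K$ is a power of $2$, and $L=2+\log_{2}K$. The constants hidden in $\lesssim$ may depend on $W$ and on the exponents involved, but never on $K$ or on the cutoff.

By a \emph{block of scale} $J$, where $J\geq1$ is an integer, we mean a linear function
\[
z=\sum_{J\le|k|\le2J}c_{k}\phi_{k}^{a},\qquad|c_{k}|\le1,
\]
with a fixed $a$. The functions $\phi_{0}^{a}$ are the blocks of scale $0$. Put
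\[
|\Psi|_{N}=\sup\left\{ \|z^{j}\Psi\|:z\text{ a block},\ 0\le j\le N\right\} .
\]
This is finite on $\cS$, since in the state $\prod\Omega_{k}$ a block of positive scale is Gaussian with variance at most $2$. If $T$ is supported in $|k|\le2K$, each component of $T\phi(s)$ is a sum of at most $L$ blocks. H\"older's inequality then gives
\begin{equation}
\|F(T\phi(s))\Psi\|\lesssim L^{N}|\Psi|_{N}\label{eq:poly}
\end{equation}
for a fixed function $F$ with $|F(x)|\lesssim1+|x|^{N}$. The same holds for functions of several such sums.

The basic estimate does not involve $W$ at all. For a block $z$ of scale $J\ge1$ and $\Psi\in\cS$,
\begin{equation}
\|z\Psi\|\lesssim\|\Psi\|+J^{-1/2}\|D\Psi\|.\label{eq:virial}
\end{equation}
To prove it, put $Y=Q+\Qb^{*}$, so that $\{Y,Y^{*}\}=D^{2}$. By (\ref{eq:Q}) we have $\{Y,\bar{\iota}_{k}+\theta_{k}\}=2k\phi_{k}$; this is the familiar exactness of $\partial_{s}\phi$ in the B-model. Hence
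\[
z=\{Y,\gamma\},\qquad\gamma=\sum_{k}\frac{c_{k}}{2k}(\bar{\iota}_{k}^{a}+\theta_{k}^{a}).
\]
Here $\gamma$ is a constant matrix of norm $\lesssim J^{-1/2}$, while $\|[Y^{*},z]\|\lesssim J^{1/2}$. Therefore
\begin{align*}
\|z\Psi\|^{2} & =\langle zY^{*}\Psi,\gamma\Psi\rangle+\langle[Y^{*},z]\Psi,\gamma\Psi\rangle+\langle z\Psi,\gamma Y\Psi\rangle\\
 & \lesssim\|\Psi\|^{2}+J^{-1/2}\|D\Psi\|\,\|z\Psi\|,
\end{align*}
and (\ref{eq:virial}) follows. Applying it to $z^{j}\Psi$ and using $\|[D,z]\|\lesssim J^{1/2}$, we get
\begin{equation}
\|z^{j+1}\Psi\|\lesssim\|z^{j}\Psi\|+\|z^{j}D\Psi\|+j\|z^{j-1}\Psi\|.\label{eq:rec}
\end{equation}

We need two consequences. The first holds for every $W$: for $u\in\cS$ and real $|\lambda|\ge1$,
\begin{equation}
\left|(D-i\lambda)^{-1}u\right|_{N}\lesssim|\lambda|^{N}|u|_{N}.\label{eq:resmom}
\end{equation}
For blocks of positive scale this follows by induction from (\ref{eq:rec}) with $D\Psi=i\lambda\Psi+u$. For those of scale $0$ it follows from (\ref{eq:weight}) with $f=z^{j}$, which is allowed since $\Psi\in\cS$.

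The second holds for confining $W$: for every $N$ there is an $M$ such that, for all cutoffs supported in $|k|\le2K$ and all $\Psi\in\cS$,
\begin{equation}
|\Psi|_{N}\lesssim L^{M}\|(1+H)^{M}\Psi\|.\label{eq:mom}
\end{equation}
Blocks of positive scale are covered by (\ref{eq:rec}). For the others put
\[
\gamma=\sum_{a}v^{a}(\phi_{0})\iota_{0}^{a},\qquad b=(1+|\phi_{0}|^{2})^{\epsilon/2},\qquad\rho=1+\int|T\phi-\phi_{0}|^{m}.
\]
Then
\[
\{Q,\gamma\}=\sum_{a}v^{a}(\phi_{0})\int\partial_{a}W(T\phi)+\sum_{a}\bar{\partial}v^{a}\wedge\iota_{0}^{a}.
\]
Expanding $\partial_{a}W$ around $\phi_{0}$, we see from (\ref{eq:conf}) that pointwise $|\{Q,\gamma\}-1|\lesssim\rho/b$ and $|\gamma|\lesssim1/b$. Taking the expectation of $\{Q,\gamma\}$ in $\Phi\in\cS$ gives
\[
\|\Phi\|\lesssim\|b^{-1}Q\Phi\|+\|b^{-1}Q^{*}\Phi\|+\|b^{-1}\rho\,\Phi\|.
\]
We set $\Phi=b^{j}\Psi$ and commute the powers of $b$ through, using $|db|\lesssim1$:
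\[
\|b^{j}\Psi\|\lesssim\|Db^{j-1}\Psi\|+\|b^{j-1}\rho\,\Psi\|\lesssim\|b^{j-1}D\Psi\|+\|b^{j-1}\rho\,\Psi\|.
\]
By Young's inequality the last term can be replaced with $\|\rho^{j}\Psi\|$. This involves only blocks of positive scale, so by (\ref{eq:rec}) it is $\lesssim L^{jm}\|(1+H)^{jm}\Psi\|$. Induction on $j$ proves (\ref{eq:mom}).

\subsection*{Doubling the cutoff}

We shall switch on the modes $K<|k|\le2K$, called \emph{the shell}, gradually. Given $T$ and $0\le t\le1$, put
\[
\xi=\sum_{|k|\le K}T_{k}\phi_{k}e^{iks},\qquad\eta=\sum_{K<|k|\le2K}T_{k}\phi_{k}e^{iks},\qquad w(t)=\int W(\xi+t\eta).
\]
This is the function $w$ of a cutoff depending on $t$. The corresponding operators on $\cH_{2K}$ get a subscript $t$, and a dot means $d/dt$. Let $\Pi$ be the orthogonal projection onto $\cH_{K}$, and let $\Psi\in\cS_{2K}$.

The operator $D_{t}-D_{0}$ is a matrix of pointwise norm $\lesssim|\partial w(t)-\partial w(0)|$. By Bessel's inequality,
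\[
|\partial w(t)-\partial w(0)|^{2}\le\int|dW(\xi+t\eta)-dW(\xi)|^{2}+t^{2}\int|dW(\xi+t\eta)|^{2},
\]
so (\ref{eq:poly}) gives $\|(D_{t}-D_{0})\Psi\|\lesssim tL^{m}|\Psi|_{m}$. Now $D_{0}$ commutes with $\Pi$, and $H_{0}\ge K$ on the range of $1-\Pi$. Hence
\begin{equation}
K^{1/2}\|(1-\Pi)\Psi\|\lesssim\|(1-\Pi)D_{t}\Psi\|+tL^{m}|\Psi|_{m}.\label{eq:vac}
\end{equation}

In the state $\Pi\Psi$ the loop $\eta$ is Gaussian and independent of $\xi$. Its components are independent, with
\[
\mathbb{E}\,\eta^{a}(s)\eta^{a}(s')=0,\qquad\mathbb{E}\,\eta^{a}(s)\bar{\eta}^{a}(s')=g(s-s'),\qquad g(s)=\sum_{K<|k|\le2K}\frac{T_{k}^{2}}{2|k|}e^{iks}.
\]
The Fourier coefficients of $g$ lie in $[0,1/K]$ and their sum is at most $1$. So those of every positive power of $g$ lie in $[0,1/K]$ too. For a function $F$ on the circle and a multi-index $\alpha\ne0$, Wick's formula gives
\[
\mathbb{E}\left|\int F\eta^{\alpha}\right|^{2}=\alpha!\iint F(s)\bar{F}(s')g(s-s')^{|\alpha|}\le\frac{\alpha!}{K}\int|F|^{2}.
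\]
The function $\dot{w}$ is a combination, with bounded coefficients, of the integrals $\int\partial^{\alpha}W(\xi)\eta^{\alpha}$ with $\alpha\ne0$. As $\Pi$ commutes with functions of $\xi$, we find $\|\dot{w}\Pi\Psi\|\lesssim K^{-1/2}L^{m}|\Psi|_{m}$. We insert this, (\ref{eq:poly}) and (\ref{eq:vac}) into
\[
\|\dot{w}\Psi\|^{2}=\langle\dot{w}\Psi,\dot{w}\Pi\Psi\rangle+\langle|\dot{w}|^{2}\Psi,(1-\Pi)\Psi\rangle
\]
and obtain
\begin{equation}
\|\dot{w}\Psi\|\lesssim K^{-1/4}L^{2m}\left(|\Psi|_{2m}+\|D_{t}\Psi\|\right).\label{eq:small}
\end{equation}
This is useful because the derivatives of the supercharges are commutators with $\dot{w}$ and its conjugate:
\begin{equation}
\dot{Q}=[\Qb,\dot{w}],\qquad\dot{D}=[D',f],\quad\text{where }f=\pm2\operatorname{Re}\dot{w}.\label{eq:dot}
\end{equation}

\subsection*{The limit}

We can now prove part (1). Fix $u\in\cS$ and take $K$ so large that $u\in\cS_{K}$; in this subsection the constants may depend on $u$. For real $|\lambda|\ge1$ let $R_{t}=(D_{t}-i\lambda)^{-1}$. Since $R_{t}u$ is a Schwartz form, the resolvent identity shows that it is differentiable in $t$, with derivative $-R_{t}\dot{D}R_{t}u$. By (\ref{eq:dot}) and the relation $D_{t}'R_{t}=-R_{t}^{*}D_{t}'$, this derivative equals
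\[
-R_{t}D_{t}'\,fR_{t}u-R_{t}\,fR_{t}^{*}D_{t}'u.
\]
The operators $R_{t}D_{t}'$ and $R_{t}$ have norm at most $1$. The vector $D_{t}'u$ is a fixed element of $\cS$ (its value for $W=0$) plus a matrix of size $\lesssim|\partial w(t)|$ applied to $u$, so $|D_{t}'u|_{2m}\lesssim L^{m}$. Thus (\ref{eq:resmom}) and (\ref{eq:small}) give
\[
\Bigl\|\frac{d}{dt}R_{t}u\Bigr\|\lesssim|\lambda|^{2m}K^{-1/4}L^{3m}\lesssim|\lambda|^{2m}K^{-1/5}.
\]
Let $T|_{K}$ be the truncation of $T$ to $|k|\le K$. Summing over the successive shells we get, for every cutoff,
\begin{equation}
\left\| (D_{T}-i\lambda)^{-1}u-(D_{T|_{K}}-i\lambda)^{-1}u\right\| \lesssim|\lambda|^{2m}K^{-1/5}.\label{eq:cauchy}
\end{equation}

Let a subscript $K$ on an operator refer to the sharp cutoff $1|_{K}$. For fixed $K$ and $T\to1$ we have $D_{T|_{K}}\to D_{K}$ on $\cS$, and therefore $(D_{T|_{K}}-i\lambda)^{-1}u\to(D_{K}-i\lambda)^{-1}u$. By (\ref{eq:cauchy}) and the density of $\cS$, the resolvents $(D_{T}-i\lambda)^{-1}$ have a strong limit $R(\lambda)$, the same for all sequences $T\to1$.

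The operators $R(\lambda)$ satisfy the resolvent identity, so they have a common range. Since $\|D_{K}u\|\lesssim L^{m}$, (\ref{eq:cauchy}) also gives
\[
\|u+i\lambda R(\lambda)u\|\lesssim L^{m}/\lambda+\lambda^{2m+1}K^{-1/5}\qquad(\lambda\geq1).
\]
The right side tends to $0$ for $\lambda=L^{m+1}$ and $K\to\infty$, so the range is dense. The Trotter--Kato theorem \cite[Theorem VIII.22]{rs} says that if the resolvents of self-adjoint operators converge strongly at $i$ and $-i$ to operators with dense range, then the limits are the resolvents of a self-adjoint operator. In that case all bounded continuous functions of the operators converge strongly \cite[Theorem VIII.20]{rs}.

So for both signs $D_{T}$ has a self-adjoint limit $D$, the operators $H_{T}$ converge to $H=D^{2}/2$, and $D_{T}(1+H_{T})^{-1/2}$ converges strongly. Taking the sum and the difference over the two signs, and then the components of degree $\pm1$, we see that each supercharge times $(1+H_{T})^{-1/2}$ converges strongly. These operators are uniformly bounded and commute with $(1+H_{T})^{-1}$. Their limits thus commute with $H$, and multiplied by $(1+H)^{1/2}$ they act on $\cH^{\infty}$. On each $\cH_{\ell}$ the relations (\ref{eq:susy}), multiplied by $(1+H_{T})^{-1}$, pass to the limit. They imply $H\ge|P|$, and part (1) is proved.

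\subsection*{Small eigenvalues}

In the rest of the proof $W$ is confining and the cutoffs are sharp, so that the family $w(t)$ leads from $1|_{K}$ to $1|_{2K}$. We work at a fixed momentum $\ell$, on which the constants may depend.

By (\ref{eq:mom}) and ellipticity, $H_{t}$ has compact resolvent on $\cH_{2K}$, and its smooth vectors are exactly $\cS_{2K}$. For the same reasons, for fixed $K$ the norms $\|(1+H_{t})^{j}\Psi\|$ define the Schwartz topology, uniformly in $t$. Put $X_{t}=Q_{t}+Q_{t}^{*}$, and let
\[
0\le\nu_{1}(t)\le\nu_{2}(t)\le\dots
\]
be the eigenvalues of $X_{t}^{2}=H_{t}-\ell$ on $\cH_{2K,\ell}$. We claim that they can change only by a \emph{factor} close to $1$. More precisely, for every $E>0$ there is a constant $C$ such that for all large $K$, all $j$ and all $t,t'\in[0,1]$,
\begin{equation}
\min(\nu_{j}(t'),E)\le e^{CK^{-1/3}}\min(\nu_{j}(t),E).\label{eq:ratio}
\end{equation}

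Let $I$ be the contraction with the holomorphic Euler field of the shell, and let $G=\{\Qb,I\}$:
\[
I=\sum_{K<|k|\le2K}\phi_{k}\iota_{k},\qquad G=\sum_{K<|k|\le2K}(\phi_{k}B_{k}+\theta_{k}\iota_{k}).
\]
We have $\{Q,I\}=t\dot{w}$. Together with (\ref{eq:dot}) and $\{Q,\Qb\}=0$ this gives
\begin{equation}
t\dot{Q}=[\Qb,\{Q,I\}]=[G,Q].\label{eq:conj}
\end{equation}
So for $t>0$ the differential changes by an infinitesimal conjugation. We have to estimate its generator $G/t$.

Let $U_{t}\subset\cS_{2K,\ell}$ be the spectral subspace where $X_{t}^{2}\le E$, and let the constants depend on $E$. The four supercharges preserve $U_{t}$ and have norm $\lesssim1$ on it. If $\beta$ is the norm of the restriction of $1-\Pi$ to $U_{t}$, then (\ref{eq:vac}) and (\ref{eq:mom}) give $K^{1/2}\beta\lesssim\beta+tL^{M}$ for some $M$. For large $K$ it follows that $\beta\lesssim tK^{-1/2}L^{M}$.

Since $I$ changes the degree in the shell variables, $\Pi I\Pi=0$. Thus for unit vectors $\Phi,\Psi\in U_{t}$,
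\[
|\langle\Phi,I\Psi\rangle|=\left|\langle(1-\Pi)\Phi,I\Psi\rangle+\langle I^{*}\Pi\Phi,(1-\Pi)\Psi\rangle\right|\le\beta\left(\|I\Psi\|+\|I^{*}\Pi\Phi\|\right).
\]
The pointwise norm of $I$ is $(\int|\eta|^{2})^{1/2}$, so $\|I\Psi\|\lesssim|\Psi|_{1}$ and $\|I^{*}\Pi\Phi\|\lesssim1$. By (\ref{eq:mom}), $|\langle\Phi,I\Psi\rangle|\lesssim tK^{-1/3}$. As $\Qb$ and $\Qb^{*}$ preserve $U_{t}$, we conclude that
\begin{equation}
|\langle\Phi,G\Psi\rangle|\lesssim tK^{-1/3}\|\Phi\|\,\|\Psi\|\qquad(\Phi,\Psi\in U_{t}).\label{eq:G}
\end{equation}

Now let $t>0$ and $\nu=\nu_{j}(t)<E$, and let $\Psi$ be a unit vector in the span of the first $j$ eigenvectors. By (\ref{eq:conj}),
\[
t\langle X\Psi,\dot{X}\Psi\rangle=\langle X\Psi,GQ\Psi\rangle-\langle Q^{*}X\Psi,G\Psi\rangle+\langle QX\Psi,G^{*}\Psi\rangle-\langle X\Psi,G^{*}Q^{*}\Psi\rangle.
\]
Each term contains two of the operators $X,Q,Q^{*}$, and each of these contributes a factor at most $\nu^{1/2}$. So (\ref{eq:G}) gives $|\langle X\Psi,\dot{X}\Psi\rangle|\lesssim K^{-1/3}\nu$. Expanding $\|X_{t+\tau}\Psi\|^{2}$ in $\tau$ and using the min-max principle, we get
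\[
\min(\nu_{j}(t+\tau),E)\le(1+CK^{-1/3}|\tau|)\min(\nu_{j}(t),E)+O(\tau^{2}).
\]
By (\ref{eq:mom}) the error is uniform in $t$ (it may depend on $K$). The inequality is trivial if $\nu_{j}(t)\ge E$, and at $t=0$ the same expansion gives it with an error $O(\tau)$. Going from $t$ to $t'$ in equal steps whose length tends to zero proves (\ref{eq:ratio}).

For $K\ge E+|\ell|$ the eigenvalues below $E$ at $t=0$ are those of $H_{K}-\ell$ on $\cH_{\ell}$, and at $t=1$ they are those of $H_{2K}-\ell$. The product of the factors $e^{CK^{-1/3}}$ over all large powers of $2$ is less than $2$. Comparing all large $K$ with a fixed one, we obtain two facts.

First, the number of eigenvalues of $H_{K}-\ell$ on $\cH_{\ell}$ below $E/2$ stays bounded. The rank of the spectral projection of an open interval cannot increase in a strong resolvent limit, and $E$ was arbitrary. So $H$ has compact resolvent on each $\cH_{\ell}$. Since $H\ge|P|$, part (2) follows.

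Second, there are $r\ge0$ and $\kappa>0$ such that for all large $K$ and all $t$,
\begin{equation}
\nu_{1}(t)=\dots=\nu_{r}(t)=0,\qquad\nu_{r+1}(t)\ge\kappa.\label{eq:gap}
\end{equation}
Hence the kernel $Z$ of $H-\ell$ on $\cH_{\ell}$ has dimension at most $r$. By part (2) and (\ref{eq:susy}), $Z$ is the cohomology of $(\cH_{\ell}^{\infty},Q)$. In the same way $Z_{t}=\ker X_{t}$ is the cohomology of $(\cS_{2K,\ell},Q_{t})$.

\subsection*{Cohomology of $Q$ with a cutoff}

Let $K\ge\ell$. We split
\[
Q_{t}=Q^{\circ}+\sigma_{t},\qquad Q^{\circ}=\sum_{k\ne0}\bar{\theta}_{k}A_{k},\qquad\sigma_{t}=\bar{\theta}_{0}A_{0}+\sum_{k}\theta_{k}w_{k}(t).
\]
The operator $\{Q^{\circ},Q^{\circ*}\}$ is a harmonic oscillator. On forms in the non-zero modes its kernel is generated from $\prod\Omega_{k}$ by
\[
x_{k}=B_{k}^{*}/2k,\qquad y_{k}=B_{k},\qquad\theta_{k},\qquad\iota_{k}\qquad(k\ne0).
\]
These operators satisfy the relations defining $\cC$, and the same ones kill the vacuum. So the part of the kernel of momentum $\ell$ is the finite-dimensional space $F_{\ell}$ for which $\cC_{\ell}=\C[x_{0},\theta_{0}]\otimes F_{\ell}$. Setting $x_{0}=\phi_{0}$, the kernel in $\cS_{2K,\ell}$ is
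\[
\cA_{\ell}=(\text{Schwartz forms on }\C^{n})\otimes F_{\ell}.
\]

Let $i$ be the inclusion of $\cA_{\ell}$ and $p$ the orthogonal projection onto it. Let $h=Q^{\circ*}\{Q^{\circ},Q^{\circ*}\}^{-1}(1-ip)$. Expansion in Hermite functions shows that these maps are continuous in the Schwartz topology. We have $\{Q^{\circ},h\}=1-ip$ and $h^{2}=hi=ph=0$.

Call the number of factors $d\bar{\phi}_{k}^{a}$ with $k\ne0$ the \emph{height} of a form. The whole of $\cA_{\ell}$ has a single height, $\sigma_{t}$ preserves the height, and $h$ lowers it. So the sums
\[
i_{t}=\sum_{j\ge0}(-h\sigma_{t})^{j}i,\qquad p_{t}=\sum_{j\ge0}p(-\sigma_{t}h)^{j}
\]
are finite, and
\begin{equation}
\dot{p}_{t}i_{t}=0,\qquad p_{t}Oi_{t}=pOi_{t}=pOi\quad\text{for every }O\text{ preserving the height.}\label{eq:height}
\end{equation}
The homological perturbation lemma (see \cite{cr}) says that $i_{t}$ and $p_{t}$ are mutually inverse homotopy equivalences between $(\cS_{2K,\ell},Q_{t})$ and $\cA_{\ell}$ with the differential $p\sigma_{t}i_{t}=p\sigma_{t}i$.

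To compute this differential, write $\phi_{k}=x_{k}+A_{k}/2k$ for $k\ne0$. The $A_{k}$ commute with each other and with the $x$'s and $\theta$'s. Moreover $A_{k}i=0$ for $k>0$ and $pA_{k}=0$ for $k<0$. So in $p\sigma_{t}i$ we may replace each $\phi_{k}$ by $x_{k}$. Only the modes $|k|\le\ell$ then contribute, and on them the cutoff equals $1$. Hence
\[
p\sigma_{t}i=\bar{\partial}+\delta,
\]
with $\bar{\partial}$ acting in $x_{0}$. This depends neither on $t$ nor on $K$.

It remains to pass from Schwartz forms to polynomials. Let $\cA_{\ell}^{c}\subset\cA_{\ell}\subset\cA_{\ell}^{\infty}$ be the versions of this complex with compactly supported and with arbitrary smooth coefficients. We claim that the inclusions
\begin{equation}
\cA_{\ell}\longrightarrow\cA_{\ell}^{\infty}\longleftarrow\cC_{\ell}\label{eq:zigzag}
\end{equation}
are quasi-isomorphisms. We have $\{\delta,\iota_{0}^{a}\}=(\partial_{a}W)_{0}$. On $\cC_{\ell}$ this differs from $\partial_{a}W(x_{0})$ by a nilpotent operator, as every other monomial in it contains some $x_{k}$ with $k<0$. So the cohomology of $\cC_{\ell}$ is a finitely generated $\C[x_{0}]$-module supported on the finite set of critical points of $W$. It is therefore finite-dimensional, and by flatness it does not change when we pass to sheaves of holomorphic functions. Dolbeault's lemma now proves the claim for the right arrow.

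For the left arrow take $\gamma=\sum_{a}\overline{\partial_{a}W}|dW|^{-2}\iota_{0}^{a}$ outside a compact subset of $\C^{n}$. Its derivatives grow at most polynomially, so it acts on $\cA_{\ell}/\cA_{\ell}^{c}$ and on $\cA_{\ell}^{\infty}/\cA_{\ell}^{c}$. There $\{\bar{\partial}+\delta,\gamma\}$ is $1$ plus two commuting nilpotent operators, one coming from the nilpotent parts just mentioned and the other from $\bar{\partial}\gamma$. Both quotients are thus acyclic, which proves the claim.

We have obtained isomorphisms
\[
\chi_{t}:\Coh(\cC_{\ell},\delta)\cong\Coh(\cA_{\ell})\longrightarrow Z_{t},
\]
inverse to $\Psi\mapsto[p_{t}\Psi]$. At $t=0$ both $h$ and $\sigma_{0}$ preserve $\cS_{K}$, so $\chi_{0}$ coincides with the map $\chi_{1}$ of the previous doubling.

These isomorphisms take $d^{\mathrm{ch}}$ to $\Qb_{t}$. Indeed,
\[
\Qb_{t}=\sum_{k}\theta_{k}B_{k}+[Q_{t},\bar{w}],
\]
and the last term sends closed forms to exact ones. The first term preserves the height, so by (\ref{eq:height}) it induces $\sum\theta_{k}y_{k}=d^{\mathrm{ch}}$, which commutes with the inclusions (\ref{eq:zigzag}).

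\subsection*{Harmonic representatives}

To finish, we show that the maps $\chi_{t}$ converge as $K\to\infty$.

Let $\pi_{t}$ be the orthogonal projection onto $Z_{t}$. By (\ref{eq:gap}) it is a contour integral of $(X_{t}^{2}-\zeta)^{-1}$ over $|\zeta|=\kappa/2$. These resolvents are uniformly bounded for each of the norms $\|(1+H_{t})^{j}\Psi\|$, hence equicontinuous on $\cS_{2K,\ell}$. By the resolvent identity they, and with them $\pi_{t}$, depend smoothly on $t$ as operators on $\cS_{2K,\ell}$. The map $p_{t}$ is polynomial in $t$. The map from cocycles of $\cA_{\ell}$ to their classes is continuous, since $\cA_{\ell}$ is a Fr\'echet complex with finite-dimensional cohomology. So for a fixed class $c$ the form $\Psi=\chi_{t}c$ is a smooth function of $t\in[0,1]$ with values in $\cS_{2K,\ell}$.

We estimate the two components of $\dot{\Psi}$ for $t>0$, beginning with $\pi_{t}\dot{\Psi}$. Differentiating $p_{t}Q_{t}=(\bar{\partial}+\delta)p_{t}$ and using (\ref{eq:conj}), we see that $t\dot{p}_{t}+p_{t}G$ is a chain map. By (\ref{eq:height}) its composition with $i_{t}$ is
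\[
pGi=\sum_{K<|k|\le2K}(x_{k}y_{k}+\theta_{k}\iota_{k})=0.
\]
The last equality holds because the shell modes are not excited in $F_{\ell}$: for $k>0$ both terms kill the vacuum, and for $k<0$ they multiply it by $-n$ and $n$. So $t\dot{p}_{t}+p_{t}G$ is zero on cohomology.

Differentiating $Q_{t}\Psi=0$ shows that $t\dot{\Psi}-G\Psi$ is closed. Differentiating $[p_{t}\Psi]=c$ shows that its class is
\[
[p_{t}(t\dot{\Psi}-G\Psi)]=-[(t\dot{p}_{t}+p_{t}G)\Psi]=0.
\]
It is therefore exact, and $t\pi_{t}\dot{\Psi}=\pi_{t}G\Psi$. By (\ref{eq:G}),
\[
\|\pi_{t}\dot{\Psi}\|\lesssim K^{-1/3}\|\Psi\|.
\]

For the other component we differentiate $X_{t}\Psi=0$ and use (\ref{eq:dot}):
\[
(1-\pi_{t})\dot{\Psi}=-X_{t}^{-1}(1-\pi_{t})\left([\Qb,\dot{w}]+[\overline{\dot{w}},\Qb^{*}]\right)\Psi.
\]
By (\ref{eq:gap}) and $\{\Qb,\Qb^{*}\}=X_{t}^{2}+2\ell$, the operator $X_{t}^{-1}(1-\pi_{t})$ and its products with $\Qb$ and $\Qb^{*}$ are bounded independently of $K$ and $t$. The vectors $\Psi$, $\Qb\Psi$, $\Qb^{*}\Psi$ lie in $Z_{t}$, and by (\ref{eq:small}) and (\ref{eq:mom}) multiplication by $\dot{w}$ has norm $\lesssim K^{-1/5}$ on this space. Altogether
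\[
\|\dot{\Psi}\|\lesssim K^{-1/5}\|\Psi\|.
\]

The numbers $K^{-1/5}$ are summable over the powers of $2$. Hence $\chi_{0}c$ converges in $\cH$ as $K\to\infty$, and its limit $\chi c$ is non-zero if $c\ne0$. By part (1) the limit lies in $Z$. So $\chi$ is an injection of the $r$-dimensional space $\Coh(\cC_{\ell},\delta)$ into $Z$, and since $\dim Z\le r$ it is an isomorphism. It preserves the degree, and its construction involved no choices. This is part (3).

The relation $\Qb_{K}\chi_{0}=\chi_{0}d^{\mathrm{ch}}$ passes to the limit by part (1). On $Z$ we have $\{\Qb,\Qb^{*}\}=2\ell$, so $\Qb$ is acyclic there if $\ell\neq0$ and zero if $\ell=0$. Finally $\{\Delta,\Delta^{*}\}=2H$, so the cohomology of $\Delta$ is $\ker H$, which is the space $Z$ for $\ell=0$. The complex $(\cC_{0},\delta)$ consists of the polynomial forms on $\C^{n}$ with the differential $dW\wedge$. As the critical points are isolated, its cohomology is the Jacobian ring in degree $n$. This proves part (4), and the theorem.

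\subsection*{Final remarks}

1. Let $W$ be quasihomogeneous with weights $0<q_{a}<1$ and an isolated critical point. Give $\phi^{a},\bar{\phi}^{a},d\phi^{a},d\bar{\phi}^{a}$ the charges $q_{a},-q_{a},q_{a}-1,-q_{a}$, and normalize the total charge $\mathsf{J}$ to vanish on each $\Omega_{k}$. It commutes with $Q_{t}$, $Q_{t}^{*}$, $i$, $p$ and $h$, so $\chi$ preserves it. In $\cC_{\ell}$ each charge has finite multiplicity, and taking Euler characteristics in part (3) gives
\[
\sum_{\ell\ge0}\mathsf{q}^{\ell}\operatorname{Str}_{H=P=\ell}\mathsf{y}^{\mathsf{J}}=\prod_{a=1}^{n}\frac{\vartheta(\mathsf{y}^{q_{a}-1})}{\vartheta(\mathsf{y}^{q_{a}})},\qquad\vartheta(\mathsf{y})=\prod_{k\ge0}(1-\mathsf{q}^{k}\mathsf{y})(1-\mathsf{q}^{k+1}\mathsf{y}^{-1}).
\]
Up to normalization this is Witten's formula \cite{wi} for the elliptic genus. It thus holds for the interacting Hamiltonian with periodic boundary conditions, for every such $W$.

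2. Part (3) also sees states which cancel in the index. For example, \emph{for confining $W$ there is a state with $H=P>0$ if and only if $W$ has a degenerate critical point.} Indeed, directly from the definition of $\delta$, the group $\mathrm{H}^{n+1}(\cC_{1},\delta)$ is the cokernel of the Hessian matrix of $W$ over the Jacobian ring. This is non-zero if some critical point is degenerate. Conversely, complete $\cC_{\ell}$ at a non-degenerate critical point, taken as the origin, and filter it by giving $x,\theta$ the order $1$ and $y,\iota$ the order $-1$. In suitable linear coordinates the leading part of $\delta$ is $\sum\theta_{k}x_{-k}$. Its anticommutator with $\sum ky_{k}\iota_{-k}$ is $\ell$, so such a point contributes nothing for $\ell>0$.

3. The proof uses the flatness of $\C^{n}$ and the compactness of the circle. It says nothing about the infinite volume or the conformal limit. For curved targets the relation of the BPS states with the chiral de Rham complex is subject to instanton corrections \cite{ka}, so that part (3) cannot be taken for granted there. Also, our cutoffs differ from those of \cite{jlw2}, and we have not compared the two limits for $n=1$.

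\end{document}
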